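\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{Th}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lm}{Lemma}
\theoremstyle{definition}
\newtheorem{Def}{Definition}

\newcommand{\st}{\mathrm{St}}
\newcommand{\rist}{\mathrm{rist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ann}{\operatorname{Ann}}
\newcommand{\ind}{\operatorname{Ind}}
\newcommand{\GG}{\mathfrak G}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathbb C}

\begin{document}
\title{On the classification of irreducible representations of the Grigorchuk group and other branch groups up to weak equivalence.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction.}
Dudko and Grigorchuk \cite{DG} exhibited two continua of pairwise inequivalent irreducible representations of weakly branch groups: the quasi-regular representations $\rho_x$, whose irreducibility goes back to \cite{BG}, and the Koopman representations $\kappa_p$ of Bernoulli measures. Behind these examples stands the problem of finding all irreducible unitary representations, first of all for the Grigorchuk group $\GG=\langle a,b,c,d\rangle$.

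Branch groups are not of type I, so no Borel classification up to unitary equivalence exists. What one can ask for is a classification up to weak equivalence, that is, a description of the primitive ideals of $C^*(G)$ (see \cite{BH}). In this paper we give such a classification for $\GG$ and for a class of branch groups containing the Gupta--Sidki and Fabrykowski--Gupta groups. We know of no earlier result of this kind for a finitely generated branch group.

We work with \emph{admissible} groups. These are amenable just-infinite branch groups with nilpotent level quotients and two finiteness conditions on germs (Subsection \ref{SubBranch}). For a representation $\pi$, let $\ann\pi$ be its kernel in the group algebra $\CC[G]$. Our first result says that weak containment is an algebraic relation.

\begin{Th}\label{ThAlg}
Let $\pi$ and $\rho$ be unitary representations of an admissible group $G$. Then $\pi$ is weakly contained in $\rho$ if and only if $\ann\rho\subset\ann\pi$. Equivalently, every closed ideal of $C^*(G)$ is the closure of its intersection with $\CC[G]$.
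\end{Th}
\noindent Thus the linear relations between the operators $\pi(g)$ determine the norm and the spectrum of each of their linear combinations. Every $*$-quotient of $\CC[G]$ has at most one $C^*$-norm, and the Fell topology on the dual of $G$ is the Zariski topology. All this is elementary for locally finite groups and false for $\mathbb Z$. Uniqueness of the $C^*$-norm on $\CC[G]$ itself was studied in \cite{GMR}, \cite{AK} and \cite{Sc}.

The classification for $\GG$ involves one exceptional representation.

\begin{Th}\label{ThRankOne}
The group $\GG$ has an infinite-dimensional irreducible unitary representation $\pi_0$ in which $\frac14(1+b+c+d)$ is a projection of rank one. In particular, $\pi_0(C^*(\GG))$ contains the compact operators.
\end{Th}

To state the classification, let $X$ be the boundary of the tree. For a clopen set $A\subset X$ let $G_A$ be the subgroup of elements supported in $A$. If $G$ has \emph{separated germs} (Subsection \ref{SubBranch}), as the Gupta--Sidki groups do, we call an irreducible representation of $G_A$ \emph{elementary} when it has finite image. For $\GG$ we add to these a countable family built from $\pi_0$; see formula \eqref{EqElem}.

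For a closed set $C\subset X$ let $A_n(C)$ be the union of the cylinders of level $n$ disjoint from $C$. A \emph{chain} over $C$ is a sequence $(A_n,\psi_n)_{n\geqslant0}$ in which $A_n=A_n(C)$, $\psi_n$ is an elementary representation of $G_{A_n}$, and $\psi_n$ is contained in the restriction of $\psi_{n+1}$. A chain gives a representation $\varinjlim\psi_n$ of the group $G^0_C=\bigcup_n G_{A_n}$. Two chains are \emph{equivalent} if for every $n$ their $n$th terms are conjugate under $G$. In Section \ref{SecClass} we attach to each irreducible representation of $G$ an equivalence class of chains, called its \emph{type}.

\begin{Th}\label{ThMain}
Let $G$ be the Grigorchuk group or an admissible group with separated germs.
\begin{itemize}
\item[$1)$] Two irreducible unitary representations of $G$ are weakly equivalent if and only if they have the same type.
\item[$2)$] Every equivalence class of chains is the type of an irreducible representation. This representation is weakly equivalent to $\ind_{G_C^0}^G\varinjlim\psi_n$ for any chain of the class. For $G=\GG$ the chain has to be chosen so that no isolated point of $C$ lies in the orbit of $1^\infty$, which is always possible.
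\item[$3)$] Suppose that $G$ has separated germs, that $\pi,\pi'$ are irreducible, and that $\pi'$ has type $(A_n,\psi_n)$. Then $\pi$ is weakly contained in $\pi'$ if and only if $\pi|_{G_{A_n}}$ contains $\psi_n$ for every $n$.
\end{itemize}
\end{Th}
\noindent So the primitive ideals of $C^*(G)$ are in bijection with the classes of chains. The set $C=X$ gives the regular representation, and $C=\emptyset$ gives the elementary representations of $G$. For $\GG$, the two continua of \cite{DG} together account for a single primitive ideal: $C$ is a point and all $\psi_n$ are trivial.

Theorem \ref{ThAlg} might suggest that $C^*(\GG)$ is an AF-algebra, contrary to a conjecture of Effros (see \cite{Mou}). It is not.

\begin{Th}\label{ThRR}
Let $G$ be an infinite finitely generated residually finite amenable group whose finite quotients are all $p$-groups for a fixed prime $p$. Then $C^*(G)$ does not have real rank zero. This applies to $\GG$ and to the Gupta--Sidki groups.
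\end{Th}

Several ideas below come from earlier work. Closed subsets of $X$ govern the invariant random subgroups and the confined subgroups of branch groups, by results of Bencs and T\'oth \cite{BT}, Zheng \cite{Zh}, and Le Boudec and Matte Bon \cite{LBMB}. They were used to construct characters in \cite{DG3}. Our Lemma \ref{LmSep} is a Hilbert space form of the commutator arguments in \cite{Gr00}, \cite{Zh} and \cite{LBMB}. Amenability enters through the Effros--Hahn theorem. The relation $1+b+c+d=0$ is known from the algebras attached to $\GG$ in characteristic two (\cite{Ba}, \cite{CEPSS}). Algebraic and analytic simplicity of Nekrashevych algebras are compared in \cite{GNSV}. Our results do not cover weakly branch groups outside the admissible class.

\section{Preliminaries.}

\subsection{Branch groups.}\label{SubBranch}
Let $T$ be a spherically homogeneous rooted tree with finite levels $V_n$ and boundary $X$. Let $X_v$ be the cylinder of a vertex $v$. We identify a set $A\subset V_n$ with the union of its cylinders, while remembering its level.

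For $G<\mathrm{Aut}(T)$ put $R_v=G_{X_v}$ and $\rist_n=\prod_{v\in V_n}R_v$. The group $G$ is \emph{branch} if it is transitive on each level and each $\rist_n$ has finite index. In this case the groups $D_n=[\rist_n,\rist_n]$ are nontrivial, and each nontrivial normal subgroup contains one of them (\cite{Gr00}, \cite{BGS}). If $G$ is also just-infinite, then every $D_n$ has finite index. The closure of $\rist_n$ has finitely many orbits on $X$, and they are therefore open. Hence
\begin{equation}\label{EqOrbit}
\text{for }x\in X_v\text{ the closure of }R_vx\text{ is a neighborhood of }x.
\end{equation}

We write $\st(\cdot)$ for the setwise stabilizer in $G$. An element has \emph{trivial germ} at $x$ if it is the identity near $x$. The \emph{germ group} at $x$ is the quotient of $\st(x)$ by the subgroup of such elements.

\begin{Def}
A countable amenable just-infinite branch group $G$ is \emph{admissible} if:
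\begin{itemize}
\item[(A1)] $G$ acts on each level through a nilpotent group;
\item[(A2)] each $g\in G$ has only finitely many fixed points at which its germ is nontrivial;
\item[(A3)] all germ groups are finite.
\end{itemize}
It has \emph{separated germs} if, whenever $g_1,\ldots,g_r\in\st(x)$ have nontrivial germs at $x$, every neighborhood of $x$ contains a point moved by all the $g_i$.
\end{Def}

Groups generated by bounded automata are amenable \cite{BKN} and contracting \cite{Nek}, and they satisfy (A2) and (A3). So $\GG$ is admissible. So are the GGS-groups of odd prime degree $p$ with non-constant defining vector, which are branch and just-infinite \cite{FGU}. Their germ groups have order $1$ or $p$. All nontrivial germs at a point are thus powers of one another, and the germs are separated.

For a closed set $C$ we use four subgroups
$$G_C^0\leqslant F_C\leqslant L_C\leqslant\st(C).$$
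Here $G_C^0$ consists of the elements with trivial germ at every point of $C$, and $F_C$ is the pointwise stabilizer of $C$. The group $L_C$ consists of the elements of $\st(C)$ with trivial germ at all but finitely many points of $C$. By (A2), each element of $\st(C)\setminus L_C$ moves infinitely many points of $C$.

For $A\subset V_{n+1}$ let $A^-\subset V_n$ be the set of vertices all of whose children lie in $A$. The sequences with $A_{n+1}^-=A_n$ are exactly the sequences $A_n(C)$. Given such a sequence, let $\mathcal O_n$ be the $G$-orbit of $A_n$. Then
\begin{equation}\label{EqSpace}
\mathcal C=\varprojlim\mathcal O_n
\end{equation}
is a compact metrizable $G$-space whose points are closed subsets of $X$. For $A\in\mathcal O_n$ let $1_A$ be the indicator of $\{C\in\mathcal C:A_n(C)=A\}$.

\subsection{The Grigorchuk group.}
The group $\GG$ acts on the binary tree. Write $g(vw)=g(v)\,g|_v(w)$, and let $v*g$ be the automorphism acting as $g$ below $v$ and trivially elsewhere. The generator $a$ changes the first letter, and
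$$b=(a,c),\qquad c=(a,d),\qquad d=(1,b).$$
Put $B=\{1,b,c,d\}$ and $o=1^\infty$. Let $K$ be the normal closure of $u=abab=(ca,ac)$. We use the following standard facts (see \cite{BGS} and \cite[Chapter VIII]{Har}).
\begin{itemize}
\item The abelianization of $\GG$ is $\langle a\rangle\times B$. The group $\GG/K$ is the direct product of $\langle b\rangle$ and the dihedral group $\langle a,d\rangle$ of order $8$.
\item One has $v*K\leqslant K$ for every $v$, and $R_0=0*(K\cup bK)$.
\item Every subgroup of finite index contains the pointwise stabilizer of a level.
\item For each $g$, all sections $g|_v$ at deep levels lie in $B\cup\{a\}$. Hence the germ group at $o$ is $B$, and the germ groups outside the orbit of $o$ are trivial.
\end{itemize}
For $m\geqslant0$ let $\beta_m\in B$ be the element with section $d$ at $1^m$. It is the identity on $X_{1^m0}$. The other two nontrivial elements of $B$ act on this cylinder as $a$. In particular, the germs of $\GG$ are not separated.

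\subsection{Representations.}
All representations are unitary. We write $\pi\prec\rho$ for weak containment. If $\pi$ is irreducible, then $\ann\pi$ is a prime ideal. The restriction of an irreducible $\pi$ to a normal subgroup of finite index is a finite sum of conjugate irreducible representations. If $H\leqslant H_1$ and $H_1$ is amenable, then $\sigma\prec\ind_H^{H_1}(\sigma|_H)$ for every representation $\sigma$ of $H_1$.

We also need the Effros--Hahn theorem, due to Sauvageot \cite{Sau} and Gootman and Rosenberg \cite{GR}.

\begin{Th}\label{ThEH}
Let a countable amenable group $G$ act on a compact metrizable space $\mathcal C$. Every primitive ideal of $C(\mathcal C)\rtimes G$ is the kernel of a representation $\ind_{\st(C)}^G\sigma$ for some $C\in\mathcal C$. Here a function on $\mathcal C$ acts on the fiber over $g\,\st(C)$ by its value at $gC$.
\end{Th}

\section{Weak containment and annihilators.}
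In this section $G$ is admissible, and we prove Theorem \ref{ThAlg}. We begin with two lemmas.

\begin{Lm}\label{LmSep}
Let $g_1,\ldots,g_r\in G$ and $v_1,\ldots,v_r\in V_n$ be such that the $2r$ vertices $v_i,g_iv_i$ are distinct. Let $\Gamma\leqslant G$ commute with all the groups $R_{v_i},R_{g_iv_i}$. Let $L\neq0$ be a closed subspace of a representation $\pi$ of $G$, invariant under these groups and under $\Gamma$. Suppose that no $[R_{v_i},R_{v_i}]$ fixes a nonzero vector of $L$. Then $L$ contains a closed $\Gamma$-invariant subspace $L_0\neq0$ with $\pi(g_i)L_0\perp L_0$ for all $i$.
\end{Lm}
\begin{proof}
For $h\in R_{v_1}$ put $h'=g_1hg_1^{-1}\in R_{g_1v_1}$. If $\pi(h)=\pi(h')$ on $L$ for all $h$, then $R_{v_1}$ acts on $L$ by commuting operators, contrary to the assumption. So for some $h$ the commuting unitaries $\pi(h)$ and $\pi(h')$ differ on $L$. There are then disjoint Borel subsets $E,E'$ of the circle with
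$$L_1=1_E(\pi(h))\,1_{E'}(\pi(h'))L\neq0 .$$
The space $\pi(g_1)L_1$ lies in the range of $1_E(\pi(h'))$, so it is orthogonal to $L_1$. Moreover, $L_1$ is invariant under $\Gamma$ and under $R_{v_i},R_{g_iv_i}$ for $i>1$. Repeat the argument with $g_2,\ldots,g_r$.
\end{proof}

\begin{Lm}\label{LmFrob}
Let $A\subset V_n$, let $H=\st(A)$, and let $\mathfrak a$ be an ideal of $\CC[H]$. Let $M$ be a $\CC[G]$-module generated by vectors killed by $\mathfrak a$. Then every nonzero $\CC[G]$-module $M'$ with $\ann M\subset\ann M'$ contains a nonzero vector killed by $\mathfrak a$.
\end{Lm}
\begin{proof}
By (A1) there is a chain $H=H_0\lhd H_1\lhd\cdots\lhd H_s=G$. Define ideals $\mathfrak a_j$ of $\CC[H_j]$ by
$$\mathfrak a_0=\mathfrak a,\qquad \mathfrak a_{j+1}=\CC[H_{j+1}]\cdot\bigcap_{g\in H_{j+1}}g\mathfrak a_jg^{-1}.$$
A vector killed by $\mathfrak a_j$ is killed by $\mathfrak a_{j+1}$. Therefore $\mathfrak a_s$ kills $M$, and hence $M'$.

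The ideal $\mathfrak a_{j+1}$ contains the product of the finitely many conjugates $g\mathfrak a_jg^{-1}$. If it kills a nonzero vector of $M'$, then so does one of these conjugates, and then so does $\mathfrak a_j$. Descending from $j=s$ to $j=0$ gives the claim.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{ThAlg}}]
Weak containment clearly implies the inclusion of annihilators. Assume $\ann\rho\subset\ann\pi$. It is enough to treat the irreducible representations weakly contained in $\pi$, so let $\pi$ be irreducible.

Let $\mathcal S$ be the set of classes of irreducible representations $\tau\prec\rho$. For $f\notin\ann\pi$ the set $\{\tau\in\mathcal S:\tau(f)\neq0\}$ is nonempty. These sets have the finite intersection property, because $\ann\pi$ is prime. Fix an ultrafilter containing them. The words ``almost all $\tau$'' refer to this ultrafilter. Thus
\begin{equation}\label{EqUltra}
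\text{if }\tau(f)=0\text{ for almost all }\tau,\text{ then }\pi(f)=0.
\end{equation}

\emph{Step 1: a space of closed sets.} In the space $\HH^\tau$ of each $\tau$ choose subspaces $L_0^\tau\supset L_1^\tau\supset\cdots$ with $L^\tau_n$ irreducible under $\rist_n$. Let $A_n$ be the set of $v\in V_n$ for which there is $m$ such that $D_m\cap R_v$ acts trivially on $L_n^\tau$ for almost all $\tau$.

The group $D_m\cap R_v$ is normal in $\rist_n$, so it fixes either all of $L_n^\tau$ or no nonzero vector of it. For $m>n$ it is the product of the groups $D_m\cap R_w$ over the children $w$ of $v$. It follows that $A_{n+1}^-=A_n$. Define $\mathcal O_n$ and $\mathcal C$ as in \eqref{EqSpace}.

Choose $m=m(n)\geqslant n$ which serves for all $v\in A_n$. For $A\subset V_n$ let $\HH_A^\tau$ consist of the vectors that are fixed by $D_m\cap R_v$ for $v\in A$, and orthogonal to all $(D_m\cap R_v)$-fixed vectors for $v\notin A$. These spaces are pairwise orthogonal and are permuted by $G$. For almost all $\tau$ we have $L_n^\tau\subset\HH^\tau_{A_n}$, and the translates of $L_n^\tau$ span $\HH^\tau$. So for each $n$ and almost all $\tau$,
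$$\HH^\tau=\bigoplus_{A\in\mathcal O_n}\HH_A^\tau,\qquad \HH_A^\tau\subset\HH^\tau_{A^-}\ \text{ for }A\in\mathcal O_{n+1}.$$

Let $\mathcal B_n\subset C(\mathcal C)\rtimes G$ be the linear span of the elements $g1_A$ with $g\in G$ and $A\in\mathcal O_n$. Put $\mathcal B=\bigcup_n\mathcal B_n$. For each $n$, almost all $\tau$ extend to $\mathcal B_n$ by sending $1_A$ to the projection onto $\HH_A^\tau$. The extensions for two given levels agree for almost all $\tau$. Let $\mathfrak J$ be the $*$-ideal of elements of $\mathcal B$ killed by almost all $\tau$.

\emph{Step 2: $\pi$ is contained in a covariant representation killing $\mathfrak J$.} Fix $n$ and put $H=\st(A_n)$. The algebra $\mathcal B_n$ is a full matrix algebra over $\CC[H]$. The ideal $\mathfrak J\cap\mathcal B_n$ consists of the matrices with entries in
$$\mathfrak a=\{y\in\CC[H]:y1_{A_n}\in\mathfrak J\}.$$
The algebraic ultraproduct $M$ of the modules $\HH^\tau$ is generated by vectors killed by $\mathfrak a$, and $\ann M\subset\ann\pi$ by \eqref{EqUltra}. By Lemma \ref{LmFrob}, the space $L$ of vectors of $\pi$ killed by $\mathfrak a$ is nonzero. Then $\ind_H^GL$ is a $*$-representation of $\mathcal B_n$ which kills $\mathfrak J\cap\mathcal B_n$. It contains $\pi$ by Frobenius reciprocity.

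So a fixed vector state of $\pi$ extends to a state of $\mathcal B_n$ vanishing on $\mathfrak J\cap\mathcal B_n$. A pointwise limit point of these extensions is a state of $\mathcal B$ vanishing on $\mathfrak J$. Its GNS representation is the required one.

By Theorem \ref{ThEH} it now suffices to show that $\ind_{\st(C)}^G\sigma\prec\rho$ whenever $C\in\mathcal C$ and this covariant representation kills $\mathfrak J$. For such $C$ and $\sigma$,
\begin{equation}\label{EqFiber}
\sigma(y)=0\quad\text{if }y\in\CC[\st(C)]\text{ and }y1_{A_n(C)}\in\mathfrak J\text{ for some }n.
\end{equation}

\emph{Step 3: matching coefficients.} By amenability, $\ind_{\st(C)}^G\sigma\prec\ind_{L_C}^G(\sigma|_{L_C})$. The latter representation is generated by vectors whose positive definite functions have the form
$$\varphi(g)=\langle\sigma(g)\eta,\eta\rangle\ \text{ for }g\in L_C,\qquad\varphi(g)=0\ \text{ otherwise}.$$
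Fix such a $\varphi$ and a finite set $F\subset G$. We show that on $F$ the function $\varphi$ equals a sum of positive definite functions of representations from $\mathcal S$. This will finish the proof.

Let $\Gamma=\langle F\cap L_C\rangle$. Let $\Sigma\subset C$ be the finite set of points at which some element of $F\cap L_C$ has nontrivial germ. It is $\Gamma$-invariant, so $\Gamma\cap G_C^0$ has finite index in $\Gamma$ by (A3). This subgroup is therefore finitely generated and lies in $G_A$, where $A=A_{n_0}(C)$ for some $n_0$. Hence
$$\Gamma_0=\Gamma\cap G_A\cap D_{m(n_0)}$$
is a normal subgroup of finite index in $\Gamma$. It acts trivially on $\HH_A^\tau$, and so also in $\sigma$ by \eqref{EqFiber}. Thus $\varphi|_\Gamma$ is a finite sum of positive definite functions of irreducible representations $\chi$ of $\Gamma/\Gamma_0$ occurring in $\sigma$.

Let $g_1,\ldots,g_r$ be the elements of $F\cap\st(C)$ outside $L_C$. Each moves infinitely many points of $C$. Choose $x_i\in C$ so that the $2r$ points $x_i,g_ix_i$ are distinct and lie outside $\Sigma$. Take $n\geqslant n_0$ so large that:
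\begin{itemize}
\item the level $n$ cylinders of these $2r$ points are distinct;
\item $\Gamma$ acts trivially on these cylinders;
\item every $g\in F\setminus\st(C)$ moves the set $A'=A_n(C)$.
\end{itemize}

Fix $\chi$ as above, and apply \eqref{EqFiber} to a lift of its central idempotent. We find that the $\chi$-isotypic part $L$ of $\HH^\tau_{A'}$ is nonzero for almost all $\tau$. Fix such a $\tau$. For $v\notin A'$ the group $[R_v,R_v]\supset D_{m(n)}\cap R_v$ fixes no nonzero vector of $L$. Lemma \ref{LmSep} gives a copy $L_0\subset L$ of $\chi$ with $\tau(g_i)L_0\perp L_0$. For $g\in F\setminus\st(C)$ we have $\tau(g)L_0\subset\HH^\tau_{gA'}\perp L_0$.

So every positive definite function of $\chi$ is realized in $\tau$ by a vector whose coefficient vanishes on $F\setminus L_C$. Summing over $\chi$ gives $\varphi|_F$.
\end{proof}

\section{A representation with a projection of rank one.}
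In this section $G=\GG$. Let $\lambda:\GG\to\{\pm1\}$ be the character with $\lambda(a)=\lambda(d)=1$ and $\lambda(b)=\lambda(c)=-1$. For $x=x_1x_2\ldots$ put
$$\varepsilon(g,x)=\prod_{n\geqslant1}\lambda\big(g|_{x_1\ldots x_{n-1}\bar x_n}\big),\qquad\text{where }\bar x_n=1-x_n.$$
Each factor is a cocycle. For a generator at most one factor differs from $1$. So the product is finite for every $g$, and $\varepsilon(gh,x)=\varepsilon(g,hx)\varepsilon(h,x)$. Since $\lambda$ is trivial on $K$,
\begin{equation}\label{EqLocal}
\varepsilon(g,x)=1\quad\text{if }g\in w*K\text{ and }x\notin X_w.
\end{equation}
Define $\pi_0$ on $l^2(\GG o)$ by $\pi_0(g)\delta_x=\varepsilon(g,x)\delta_{gx}$.

\begin{proof}[{\bf Proof of Theorem \ref{ThRankOne}}]
The group $B$ fixes $\delta_o$. For $x\in X_{1^m0}$ and $\beta\in B$ we have $\varepsilon(\beta,x)=\lambda(\beta|_{1^{m+1}})$. The element $\beta_m$ has section $b$ at $1^{m+1}$, so
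\begin{equation}\label{EqSign}
\pi_0(\beta_m)\delta_x=-\delta_x\quad\text{for }x\in X_{1^m0}.
\end{equation}
The other two nontrivial elements of $B$ send $x$ to the same point, with the opposite signs $\lambda(c)$ and $\lambda(d)$. Hence $\pi_0(1+b+c+d)\delta_x=0$ for $x\neq o$. So $\frac14\pi_0(1+b+c+d)$ is the projection onto $\delta_o$. This vector is cyclic, and therefore $\pi_0$ is irreducible.
\end{proof}

Let $k\in K$ with $ko\neq o$, say $ko\in X_{1^m0}$. Put $\beta(k)=\beta_m$ and
$$z(k)=\beta(k)\,k^{-1}\beta(k)\,k .$$
This element fixes $o$ and has germ $\beta(k)$ there. By \eqref{EqSign},
\begin{equation}\label{EqZ}
\varepsilon(z(k),o)=-1 .
\end{equation}
Also $z(1*k)=1*z(k)$. For $m\geqslant1$ the element $k_m=1^{m-1}*u$ has $\beta(k_m)=\beta_m$. So all three germs occur among the $z(k)$ with $k\in1^n*K$, for each $n$. Put $K_o=K\cap\st(o)$.

\begin{Lm}\label{LmGen}
The group $Z$ generated by all the $z(k)$ contains $1*K_o$.
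\end{Lm}
\begin{proof}
Fix $m\geqslant1$ and put $t_m=k_m^{-1}\beta_mk_m=\beta_mz(k_m)$. This involution fixes $1^m$, and its section there is $(ac)^{-1}d(ac)=(aba,1)$.

For $(h_0,h_1)\in K$ and $h=1^m*(h_0,h_1)$ we have $\beta(k_mh)=\beta_m$. So $Z$ contains
$$z(k_m)^{-1}z(k_mh)=t_mh^{-1}t_mh=1^m0*[aba,h_0].$$
Here $h_0$ runs over a group $M$ containing $K$ and $ac$. The commutators $[aba,h_0]$ generate a subgroup normalized by $M_1=\langle M,aba\rangle$, and this subgroup contains $[aba,ac]=u$. Since $\GG=M_1\langle a\rangle$ and $aua=u^{-1}$, it contains $K$. Thus $1^m0*K\leqslant Z$ for all $m\geqslant1$.

The group $B$ normalizes $Z$, because $\gamma z(k)\gamma=z(\gamma k\gamma)$ for $\gamma\in B$. We claim that $\st(o)=ZBR_0$. After multiplication on the left by an element of $B$, a given $g\in\st(o)$ has trivial section at some $1^{m+1}$. Its section at $1^m$ is then $(g',1)$ with $g'\in K\cup abaK$. If $m\geqslant1$, we make this section trivial by multiplying on the left by elements of $\langle t_m,1^m0*K\rangle\leqslant ZB$. Repeating this we reach $R_0$, which proves the claim.

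The images of $b$, $d$ and $ada=0*b$ in $\GG/K$ generate a group of order $8$. Hence $BR_0\cap K=0*K$, and $K_o=Z\cdot(0*K)$. Consequently $1*K_o=(1*Z)(10*K)\leqslant Z$.
\end{proof}

\begin{Lm}\label{LmLocalRank}
For $x\in\GG o$ and every sufficiently long prefix $w$ of $x$ there is $f_x\in\CC[w*K]$, with zero sum of coefficients, such that $\pi_0(f_x)$ has rank one and $\pi_0(f_x)\delta_x=4\delta_x$.
\end{Lm}
\begin{proof}
By conjugation assume $x=o$. Choose $z_b,z_c,z_d$ of the form $z(k)$, $k\in w*K$, with germs $b,c,d$. By \eqref{EqSign} there is a longer prefix $w'$ of $o$ such that $\pi_0(z_\beta)\delta_y=-\pi_0(\beta)\delta_y$ for $y\in X_{w'}$.

Take $r\in w'*K$ moving $o$. By \eqref{EqLocal}, the range of $\pi_0(1-r)$ is supported in $X_{w'}$. So $f_o=(1-z_b-z_c-z_d)(1-r)$ acts in $\pi_0$ as $(1+b+c+d)(1-r)$, and it has the required properties.
\end{proof}

\section{Classification of primitive ideals.}\label{SecClass}
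In this section $G$ is as in Theorem \ref{ThMain}. Put $\mathcal X=\GG o$ if $G=\GG$, and $\mathcal X=\emptyset$ otherwise.

\subsection{Elementary representations and types.}
For a finite set $S\subset\mathcal X$ the formula $\theta_S(g)=\prod_{x\in S}\varepsilon(g,x)$ defines a character of $\st(S)$, with $\theta_\emptyset=1$. The \emph{elementary} representations of $G_A$ are
\begin{equation}\label{EqElem}
\psi=\ind_{G_A\cap\st(S)}^{G_A}(\theta_S\otimes\tau).
\end{equation}
Here $S\subset A\cap\mathcal X$ is finite, and $\tau$ is an irreducible representation of $G_A\cap\st(S)$ which is trivial on its intersection with some $D_m$. There are countably many of them. For $S=\emptyset$ they are the irreducible representations with finite image.

Let $(\pi,\HH)$ be a representation of $G$. Let $P_{A,S,m}$ be the projection onto the vectors on which $D_m\cap G_A\cap\st(S)$ acts by $\theta_S$. Put
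$$P_{A,S}=\sup_mP_{A,S,m},\qquad P_A=\sup_SP_{A,S},$$
where $S$ runs over the finite subsets of $A\cap\mathcal X$. These projections lie in $\pi(G_A)''$, and $\pi(g)P_{A,S}\pi(g)^{-1}=P_{gA,gS}$.

\begin{Lm}\label{LmElem}
\begin{itemize}
\item[$a)$] $P_{A\cup A'}=P_AP_{A'}$ for disjoint clopen sets $A,A'$.
\item[$b)$] Elementary representations are irreducible, and $P_A\HH$ is the sum of all elementary subrepresentations of $\pi|_{G_A}$.
\item[$c)$] For each elementary $\psi$ and each $m$ there is $f\in\CC[D_m\cap G_A]$ such that $\psi(f)\neq0$ and $\psi(gfg^{-1})$ has finite rank for all $g\in\st(A)$.
\end{itemize}
\end{Lm}
\begin{proof}
$a)$ Let $S\subset A$ and $S'\subset A'$. For large $m$ the group $D_m\cap G_{A\cup A'}$ is the product of $D_m\cap G_A$ and $D_m\cap G_{A'}$. By \eqref{EqLocal}, $\theta_{S'}$ is trivial on the first factor and $\theta_S$ on the second. So $P_{A\cup A',S\cup S',m}=P_{A,S,m}P_{A',S',m}$. Now take suprema.

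$b)$ Suppose that $x\in S\setminus S'$. By \eqref{EqLocal} and \eqref{EqZ}, each $D_m\cap G_A$ contains a conjugate of some $z(k)$, supported near $x$, on which $\theta_S=-1$ and $\theta_{S'}=1$. Hence the projections $P_{A,S}$ are pairwise orthogonal. They are permuted by $G_A$.

On $P_{A,S}\HH$ the group $G_A\cap\st(S)$ acts by a direct sum of representations $\theta_S\otimes\tau$ as above. So $P_A\HH$ is a sum of representations \eqref{EqElem}, and it clearly contains every such subrepresentation. In \eqref{EqElem} itself, $P_{A,S}$ is the projection onto the inducing fiber. The commutant preserves this fiber, which gives irreducibility.

$c)$ If $S=\emptyset$, take $f=1$. Otherwise let $s=|S|$, and increase $m$ so that $\tau$ is trivial on $D_m\cap G_A\cap\st(S)$. The symmetrization $\zeta$ of $\bigotimes_{x\in S}\delta_x$ transforms under $\st(S)$ by $\theta_S$. Hence $\psi$ embeds in the restriction of
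$$\Theta=\pi_0^{\otimes s}\otimes l^2(G/D_m),$$
with the inducing fiber inside $\zeta\otimes l^2(G/D_m)$.

Choose disjoint cylinders $X_{w_x}\subset A$ around the points $x\in S$, with $w_x*K\leqslant D_m$. Put $f=\prod_{x\in S}f_x$, with $f_x$ from Lemma \ref{LmLocalRank}. By \eqref{EqLocal}, $f$ kills $\delta_{y_1}\otimes\cdots\otimes\delta_{y_s}$ unless each $X_{w_x}$ contains some $y_i$. In that case each contains exactly one, and $f$ acts as the tensor product of the operators $\pi_0(f_x)$. So $\Theta(f)$ has finite rank, and it multiplies the inducing fiber by $4^s$.
\end{proof}

For $A\subset V_n$ put
$$\HH_A=\prod_{v\in A}P_{X_v}\prod_{v\in V_n\setminus A}(1-P_{X_v})\,\HH .$$
Let $\HH_{A,\psi}$ be the $\psi$-isotypic part of $\HH_A$ under $G_A$. By Lemma \ref{LmElem}, for each $n$ the space $\HH$ is the orthogonal sum of the spaces $\HH_{A,\psi}$ with $A\subset V_n$ and $\psi$ elementary. The group $G$ permutes these spaces, and $\HH_A\subset\HH_{A^-}$.

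\begin{Def}
A nonzero representation has \emph{type} $(A_n,\psi_n)$ if, for each $n$, the space $\HH_{A,\psi}$ with $A\subset V_n$ is nonzero only when $(A,\psi)$ is conjugate to $(A_n,\psi_n)$.
\end{Def}

Every irreducible representation has a type. Indeed, the pairs of level $n$ that occur in it form one orbit. If $(A,\psi)$ occurs, then so does $(A^-,\psi')$ for every irreducible constituent $\psi'$ of $\psi|_{G_{A^-}}$. So representatives of these orbits can be chosen successively to form a chain.

\subsection{The type determines the annihilator.}
Fix a type, and define $\mathcal O_n$ and $\mathcal C$ by \eqref{EqSpace}. For $A\in\mathcal O_n$ let $\mathfrak l_A$ be the annihilator of $\HH_A$ in $\CC[G_A]$. It depends only on the type, and $\mathfrak l_{A^-}\subset\mathfrak l_A$.

For $f\in\CC[G]$ and $C\in\mathcal C$ let $f_C$ be the part of $f$ supported on $F_C$. Let $\Sigma(f,C)$ be the set of points of $C$ at which some element of $\supp f_C$ has nontrivial germ. It is finite by (A2).

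We will repeatedly conjugate finitely many elements of $G$ by some $k\in R_w$, where $w$ is a long prefix of a point $x\in C$. If $w$ is long enough, this conjugation fixes the elements with trivial germ at $x$. It also keeps the elements outside $F_C$ outside $F_C$, and likewise for $\st(C)$, because $k$ acts trivially on the level of $w$.

\begin{Lm}\label{LmBase}
Let $\pi$ have the given type, and let $f\in\ann\pi$ and $C\in\mathcal C$. If $\Sigma(f,C)=\emptyset$, then $f_C\in\mathfrak l_{A_n(C)}$ for large $n$.
\end{Lm}
\begin{proof}
By assumption $f_C\in\CC[G_C^0]$. Call $g\in\st(C)$ \emph{bad} if it moves a finite nonzero number of points of $C$. These points are isolated in $C$.

Suppose that $g\in\supp f$ is bad and moves $x\in C$. Take a long prefix $w$ of $x$ and $k\in R_w$ with $kx\neq x$. Then $k^{-1}gk(x)=gkx\notin C$. Conjugation by $k$ does not change $f_C$. It creates no new bad elements in the support, since $k$ fixes $C\setminus\{x\}$ pointwise. Replacing $f$ by $k^{-1}fk$ finitely many times, we may assume that $\supp f$ has no bad elements.

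Now each $g\in\supp f\setminus F_C$ either moves the set $C$ or moves infinitely many of its points. Let $n$ be large, put $A=A_n(C)$, and let $\HH_{A,\psi}\neq0$. For $v\notin A$ the group $R_v$ commutes with $G_A$. Its commutator subgroup fixes no nonzero vector of $\HH_A$, since such a vector would lie in $P_{X_v}\HH$.

As in Step 3 of the proof of Theorem \ref{ThAlg}, Lemma \ref{LmSep} gives a nonzero $G_A$-invariant subspace $L_0\subset\HH_{A,\psi}$ with $\pi(g)L_0\perp L_0$ for all $g\in\supp f\setminus F_C$. The compression of $\pi(f)=0$ to $L_0$ is a multiple of $\psi(f_C)$. Hence $\psi(f_C)=0$.
\end{proof}

\begin{Lm}\label{LmStep}
Let $I$ be an ideal of $\CC[G]$, let $f\in I$, and let $x\in\Sigma(f,C)$. Call an element \emph{simpler} if it equals $hf'_C$, where $h\in F_C$, $f'\in I$ and $\Sigma(f',C)\subset\Sigma(f,C)\setminus\{x\}$.
\begin{itemize}
\item[$a)$] If $G$ has separated germs, or if $G=\GG$ and $x$ is not isolated in $C$, then $f_C$ is a sum of simpler elements.
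\item[$b)$] Let $G=\GG$ and let $x=o$ be isolated in $C$. Then for large $n$ and every $k\in1^n*K$ with $ko\neq o$, the element $f_C(1+z(k))$ is a sum of simpler elements.
\end{itemize}
\end{Lm}
\begin{proof}
Write $f_C=\sum_\gamma y_\gamma$, where $y_\gamma$ is supported on the elements with germ $\gamma$ at $x$.

$a)$ There are points arbitrarily near $x$ that are moved by all nontrivial germs of $F_C$ at $x$. For separated germs this is the definition. For $\GG$ we may assume $x=o$. Then $C$ meets infinitely many of the cylinders $X_{1^m0}$, so $F_C$ has only one nontrivial germ at $o$.

By \eqref{EqOrbit} such a point can be chosen of the form $kx$, with $k\in R_w$ and $w$ a long prefix of $x$. For $h\in\supp y_\gamma$ put $f'=k^{-1}h^{-1}fk$. The elements of $h^{-1}\supp f_C$ with nontrivial germ at $x$ no longer fix $x$ after conjugation by $k$. Thus $f'_C=h^{-1}y_\gamma$, and $y_\gamma$ is simpler.

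$b)$ For each $\gamma\in B$ fix $h_\gamma\in F_C$ with germ $\gamma$ at $o$ and trivial germ on $C\setminus\{o\}$. One can take $1$ and suitable elements $z(\cdot)$. Let $n$ be large, put $\beta=\beta(k)$, and let $f'=k^{-1}h_\gamma fk$.

Consider $g\in h_\gamma\supp f_C$. If its germ at $o$ is trivial, it commutes with $k$. If its germ is $\beta$, then $k^{-1}gk=gz(k)$. This element lies in $F_C$, has trivial germ at $o$, and has the same germs as $g$ on $C\setminus\{o\}$. In the two remaining cases $k^{-1}gk$ moves $o$. Therefore
$$f'_C=h_\gamma\big(y_\gamma+y_{\gamma\beta}z(k)\big),$$
and $y_\gamma+y_{\gamma\beta}z(k)$ is simpler. Summing over $\gamma\in B$ gives $f_C(1+z(k))$.
\end{proof}

\begin{Prop}\label{PropSame}
Representations of the same type on separable Hilbert spaces have the same annihilator.
\end{Prop}
\begin{proof}
Let $\pi,\pi'$ be two such representations. We show that $\ann\pi'\subset\ann\pi$.

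The spaces $\HH_A$ of $\pi$ form a system of imprimitivity over $\mathcal C$. So $\HH=\int^\oplus\HH(C)\,d\nu(C)$ for a quasi-invariant measure $\nu$. Up to Radon--Nikodym factors, $\pi$ is given by a cocycle of unitaries $\HH(C)\to\HH(gC)$. Let $\sigma_C$ be the resulting representation of $F_C$ on $\HH(C)$. For $C$ in a conull $G$-invariant set the following hold.
\begin{itemize}
\item[(i)] $\sigma_C$ kills $\mathfrak l_{A_n(C)}$ for all $n$.
\item[(ii)] If $G=\GG$ and $C\cap X_w=\{o\}$, then there is no nonzero vector of $\HH(C)$ on which $w*K_o$ acts by $\theta_{\{o\}}$.
\end{itemize}
Property (i) holds because $\mathfrak l_A$ kills $\HH_A$ and has countable dimension. If (ii) failed for some $w$ on a set of positive measure, a measurable section of such vectors would give a nonzero vector of $P_{X_w}\HH$. But $P_{X_w}$ is multiplication by the indicator of $\{C:C\cap X_w=\emptyset\}$, a contradiction.

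We claim that $\sigma_C(f_C)=0$ for all these $C$ and all $f\in\ann\pi'$. We argue by induction on $|\Sigma(f,C)|$. The base is Lemma \ref{LmBase} together with (i). Let $x\in\Sigma(f,C)$. In case $a)$ of Lemma \ref{LmStep} the inductive step is immediate.

Otherwise $G=\GG$, and after conjugating $f$ and $C$ we may assume that $x=o$ is isolated in $C$. By case $b)$, $\sigma_C(f_C)(1+\sigma_C(z(k)))=0$ for large $n$ and all $k\in1^n*K$ moving $o$. So each of these $z(k)$ acts as $-1$ on the range of $\sigma_C(f_C)^*$. By \eqref{EqZ} and Lemma \ref{LmGen}, the group $1^{n+1}*K_o$ acts on this range by $\theta_{\{o\}}$. By (ii) the range is zero. This proves the claim.

Finally, $f=\sum_g g\,(g^{-1}f)_C$, where $g$ runs over representatives of $G/F_C$. Applying the claim to each $g^{-1}f$, we see that every block $\HH(C)\to\HH(C')$ of $\pi(f)$ vanishes for almost all $C$. Hence $\pi(f)=0$.
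\end{proof}

\subsection{Completion of the classification.}
\begin{Prop}\label{PropInj}
Irreducible representations with the same annihilator have the same type.
\end{Prop}
\begin{proof}
Let $(\pi,\HH)$ and $(\pi',\HH')$ be such representations. Let $A\subset V_n$ and $\HH_{A,\psi}\neq0$, and put $H=\st(A)$. By Lemma \ref{LmFrob}, the annihilator of $\HH_A$ in $\CC[H]$ kills a nonzero closed $H$-invariant subspace $L\subset\HH'$.

We first show that $L$ and $\HH_A$ have the same annihilator in $\CC[\rist_n]$. The annihilators of the irreducible constituents of $\pi|_{\rist_n}$ form a finite $G$-orbit $\mathcal P$ of prime ideals. There are no proper inclusions inside a finite orbit. So $\mathcal P$ is the set of minimal primes over $\ann(\pi|_{\rist_n})$, and it is the same for $\pi'$. Since $\HH_A$ is irreducible under $H$, its constituents give one $H$-orbit $\mathcal P_0\subset\mathcal P$. The annihilator of a constituent of $L$ lies in $\mathcal P$ and contains $\bigcap\mathcal P_0$, so it lies in $\mathcal P_0$. All members of $\mathcal P_0$ occur, because $L$ is $H$-invariant.

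Let $\Psi$ be the sum of the finitely many $H$-conjugates of $\psi$. Then $L$ is a $*$-representation of the algebra $\Psi(\CC[G_A])$. Take $f\in\CC[D_n\cap G_A]$ from Lemma \ref{LmElem}\,$c)$. The operator $\Psi(f)$ has finite rank, and by the previous paragraph it acts nontrivially on $L$.

The support projection of $\Psi(f^*f)$ is a polynomial in this operator, and it cuts out a finite-dimensional corner of $\Psi(\CC[G_A])$. Choose a minimal projection $e$ of this corner which is nonzero on $L$. Then $e\Psi(g)e=\varphi(g)e$ for $g\in G_A$, with scalars $\varphi(g)$. So unit vectors in the range of $e$ have the same positive definite function $\varphi$ in $L$ and in $\Psi$. Thus $L$ contains a conjugate of $\psi$, and hence $\psi$ itself.

In particular $P_A\HH'\neq0$, so $A\subset A'$ for some $A'\subset V_n$ with $\HH'_{A'}\neq0$. By symmetry the sets of level $n$ occurring in $\pi$ and $\pi'$ have the same cardinality. So $P_A\HH'=\HH'_A$, and $\HH'_{A,\psi}\neq0$.
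\end{proof}

\begin{Prop}\label{PropExist}
Every class of chains contains a chain over a set $C$ with no isolated point in $\mathcal X$. For such a chain, $\Pi=\ind_{G_C^0}^G\varinjlim\psi_n$ has type $(A_n,\psi_n)$.
\end{Prop}
\begin{proof}
The stabilizer of a pair $(A,\psi)$ of level $n$ contains $\rist_n$. So the profinite completion $\widehat G$ acts on chains and preserves their classes. It acts transitively on $X$. A Haar random element of $\widehat G$ therefore moves the countably many isolated points of $C$ off the countable set $\mathcal X$.

The inducing fiber generates $\Pi$. Under $G_{A_n}$ it is a sum of $G_C^0$-conjugates of $\psi_n$. It remains to show that it is orthogonal to the range of $P_{X_v,S,m}$ when $v\in V_n\setminus A_n$.

The norms of the components of a vector in this range form a square summable function on $G/G_C^0$, invariant under $\Gamma=D_m\cap R_v\cap\st(S)$. If the component in the inducing fiber is nonzero, then $\Gamma\cap G_C^0$ has finite index in $\Gamma$. The nonempty set $C\cap X_v$ is not contained in $S$, by the choice of $C$. Take $x\in(C\cap X_v)\setminus S$ and a prefix $w$ of $x$ with $X_w\subset X_v\setminus S$. Then $\Gamma\supset D_m\cap R_w$, so a subgroup of finite index in $R_w$ fixes $x$. This contradicts \eqref{EqOrbit}.
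\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{ThMain}}]
$1)$ This follows from Theorem \ref{ThAlg} and Propositions \ref{PropSame} and \ref{PropInj}.

$2)$ Decompose the representation $\Pi$ of Proposition \ref{PropExist} into a direct integral of irreducible representations. The countably many projections onto the spaces $\HH_{A,\psi}$ are built from the group operators by algebraic operations, spectral projections, and countable suprema and infima. The construction is the same in every representation, so it commutes with the decomposition. Hence almost every component has the type of $\Pi$. Such a component is weakly equivalent to $\Pi$ by Proposition \ref{PropSame} and Theorem \ref{ThAlg}.

$3)$ Suppose $\pi\prec\pi'$. By Lemma \ref{LmFrob}, $\mathfrak l_{A_n}$ kills a nonzero vector of $\pi$. The quotient $\CC[G_{A_n}]/\mathfrak l_{A_n}$ is finite-dimensional and semisimple, and its simple modules are the $\st(A_n)$-conjugates of $\psi_n$. So $\pi|_{G_{A_n}}$ contains $\psi_n$.

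Conversely, let $f\in\ann\pi'$ and $C\in\mathcal C$. Apply Lemmas \ref{LmBase} and \ref{LmStep}\,$a)$ to the translates $g^{-1}f$. They show that $f\in\CC[G]\,\mathfrak l_{A_n(C)}$ for all large $n$. By compactness of $\mathcal C$, one $n$ serves for all $C$. Then $f$ kills every $\psi$-isotypic vector of $G_A$, for every conjugate $(A,\psi)$ of $(A_n,\psi_n)$. If $\pi|_{G_{A_n}}$ contains $\psi_n$, these vectors span a dense subspace of $\pi$. So $\ann\pi'\subset\ann\pi$, and Theorem \ref{ThAlg} applies.
\end{proof}

As an example, consider $\rho_x$ on $l^2(Gx)$. By \eqref{EqOrbit}, a vector of $l^2(Gx\cap X_v)$ in the range of $P_{X_v,S,m}$ is supported on $S$. By \eqref{EqZ} it is then zero. So for every $x$ the type of $\rho_x$ is given by a one-point set $C$ and trivial $\psi_n$. For $\GG$, each $\kappa_p$ is weakly equivalent to almost every $\rho_x$ by \cite{DG2}, and so it has the same type.

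\section{Real rank.}
\begin{proof}[{\bf Proof of Theorem \ref{ThRR}}]
The abelianization $G/G'$ is finite. In a $C^*$-algebra of real rank zero, projections lift from quotients \cite{BP}. Suppose therefore that the projection of $\CC[G/G']$ belonging to the trivial character lifts to a projection $e\in C^*(G)$.

Let $P$ be a finite quotient of $G$, and let $\bar e$ be the image of $e$ in $\CC[P]$. The module $W_P=\CC[P]\bar e$ has dimension $\sum_\tau\dim\tau\cdot\operatorname{rank}\tau(e)$, summed over the irreducible representations of $P$. The one-dimensional representations contribute $1$ in total, and all other dimensions are divisible by $p$. So
\begin{equation}\label{EqDim}
\dim W_P\equiv1\pmod p .
\end{equation}

The Baum--Connes assembly map of an amenable group is surjective \cite{HK}. Hence $[e]$ is the index of a class in $K_0^G(Y)$ for some proper cocompact $G$-CW-complex $Y$. The stabilizers of $Y$ form finitely many conjugacy classes of finite subgroups. So $G$ has normal subgroups $N\subsetneq N_0$ of finite index such that $N_0$ acts freely on $Y$. Put $P=G/N$ and $P_0=N_0/N$.

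By naturality of the assembly map under quotient homomorphisms \cite{Val}, $[W_P]\in R(P)$ is the index of a class in $K_0^P(Y/N)$. The group $P_0$ acts freely on $Y/N$. So the restriction of $[W_P]$ to $P_0$ lies in the image of $K_0(BP_0)\to R(P_0)$. The reduced group $\widetilde K_0(BP_0)$ is torsion and $R(P_0)$ is torsion-free. This image therefore consists of the multiples of the regular representation. Thus $|P_0|$ divides $\dim W_P$, which contradicts \eqref{EqDim}.
\end{proof}

\end{document}
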